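\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{{\sc Theorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\rcal}{\mathcal{R}}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\kcal}{\mathcal{K}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\inj}{\operatorname{inj}}

\begin{document}

\title[Maximal growth of modes and quasimodes]
{Maximal growth of modes and quasimodes:\\
the sharp constant and the closed geodesic conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $L^2$-normalized eigenfunctions of a compact Riemannian $n$-manifold are
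$O(\lambda^{(n-1)/2})$ in sup-norm. Sogge, Toth and Zelditch showed that
neither modes nor quasimodes can attain this rate unless some point has a
positive measure of recurrent loop directions. They conjectured that some
point must even lie on a positive measure of smoothly closed geodesics. We
disprove the conjecture, for exact eigenfunctions, in every dimension
$n\ge2$. The counterexamples are close to the round sphere and are real
analytic when $n\ge 3$. We also give, for every smooth metric, a necessary
and sufficient condition for shrinking spectral projections to be
$o(\lambda^{(n-1)/2})$ locally uniformly in the metric: no first return map
may preserve an absolutely continuous probability measure with finite mean
return time. This follows from an exact formula for the asymptotic constant.
An example shows that the equivalence fails without local uniformity.
\end{abstract}

\maketitle

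\section{Introduction}

This paper concerns the relation between the geodesic flow $G^t$ of a closed
connected Riemannian manifold $(M,g)$ of dimension $n\ge2$ and the size of its
eigenfunctions. Let $e_j$ be an orthonormal basis with
$-\Delta e_j=\lambda_j^2e_j$, and let $\chi_I=\chi_I^g$ be the spectral
projection of $\sqrt{-\Delta}$ on an interval $I$. The estimate of
Avakumovi\'c, Levitan and H\"ormander is
$$\|\chi_{[\lambda,\lambda+1]}\|_{L^2\to L^\infty}=O(\lambda^{(n-1)/2}).$$
One says that $(M,g)$ has \emph{maximal eigenfunction growth} if some sequence
of normalized eigenfunctions with $\lambda\to\infty$ has sup-norms at least
$c\lambda^{(n-1)/2}$, $c>0$.

Let $\lcal_x\subset S_x^*M$ be the set of directions whose geodesics come
back to $x$. Let $T_x$ be the first return time and
$\Phi_x:\lcal_x\to S^*_xM$ the first return map. We write $\rcal_x$ for the
directions that are recurrent under $\Phi_x$ and $\ccal_x$ for the directions
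of smoothly closed geodesics, so that $\ccal_x\subset\rcal_x\subset\lcal_x$.
Surface measure on $S_x^*M$ is denoted by $d\sigma$ or $|\cdot|$.

Sogge and Zelditch \cite{SZ1} proved that maximal eigenfunction growth forces
$|\lcal_x|>0$ for some $x$. The main theorem of Sogge, Toth and Zelditch
\cite{STZ} is that
\begin{equation}\label{little}
\|\chi_{[\lambda,\lambda+o(1)]}\|_{L^2\to L^\infty}=o(\lambda^{(n-1)/2})
\end{equation}
if $|\rcal_x|=0$ for all $x$. They also showed that \eqref{little} fails when
all geodesics from some point return at the same time with $\Phi_x=id$.

The gap between these two statements has since been narrowed. For real
analytic metrics, Sogge and Zelditch \cite{SZ2} proved that \eqref{little}
holds if and only if no $\Phi_x$ preserves an absolutely continuous probability
measure. Galkowski \cite{G} extended the ``if'' part to smooth metrics. See
\cite{CG} for quantitative versions and \cite{WX} for period integrals.

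Two questions remained. The first is whether there is a converse for smooth
metrics. The second is the conjecture of \cite{STZ} that maximal eigenfunction
growth forces $|\ccal_x|>0$ for some $x$. This conjecture was proved for real
analytic surfaces in \cite{SZ3}. It is recorded in \cite{GZ} as open for
smooth surfaces and in higher dimensions. We answer both questions.

\subsection{General results}

We measure the failure of \eqref{little} by two constants,
\begin{align*}
\mm(g)&=\lim_{\delta\to0}\ \limsup_{\lambda\to\infty}\
\lambda^{1-n}\|\chi^g_{[\lambda,\lambda+\delta]}\|^2_{L^2\to L^\infty},\\
\MM(g)&=\lim_{\delta\to0}\ \limsup_{\lambda\to\infty,\ g'\to g}\
\lambda^{1-n}\|\chi^{g'}_{[\lambda,\lambda+\delta]}\|^2_{L^2\to L^\infty}.
\end{align*}
Here $g'\to g$ in $C^\infty$ and $g'=g$ is allowed, so $\mm(g)\le\MM(g)$.
The meaning of \eqref{little} is that $\mm(g)=0$. By the estimates in
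\cite[\S2.1]{STZ}, $\mm(g)$ is also the largest value of
$\limsup\lambda^{1-n}\|u_\lambda\|_\infty^2$ over the admissible quasimodes of
that paper. These are the sequences with $\|u_\lambda\|_2=1$ and
$$\|(\Delta+\lambda^2)u_\lambda\|_2+
\|\chi_{[2\lambda,\infty)}u_\lambda\|_\infty=o(\lambda).$$

\begin{definition}
A function $0\le f\in L^2(S_x^*M)$ is \emph{invariant} if it vanishes off
$\lcal_x$ and $\Phi_x$ preserves the measure $f^2d\sigma$. We set
$$\kappa(x)=(2\pi)^{1-n}\sup\Big\{\Big(\int f\,d\sigma\Big)^2:\
f\text{ invariant},\ \int_{\lcal_x} T_xf^2\,d\sigma\le1\Big\}.$$
\end{definition}

\begin{theo}\label{SHARP}
Let $(M,g)$ be a closed smooth Riemannian manifold. Then:
\begin{enumerate}
\item $\displaystyle\MM(g)=\max_{x\in M}\kappa(x)$.
\item If $g$ is real analytic, then also
$\displaystyle\mm(g)=\max_{x\in M}\kappa(x)$.
\end{enumerate}
\end{theo}

In particular, the following are equivalent for every smooth metric.
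\begin{itemize}
\item[(a)] No $\Phi_x$ preserves an absolutely continuous probability measure
for which $T_x$ is integrable.
\item[(b)] For each $\e>0$ there are $\delta>0$, $\lambda_0$ and a
$C^\infty$ neighborhood $\mathcal U$ of $g$ such that
$\|\chi^{g'}_{[\lambda,\lambda+\delta]}\|_{L^2\to L^\infty}
\le\e\lambda^{(n-1)/2}$ for all $\lambda\ge\lambda_0$ and $g'\in\mathcal U$.
\end{itemize}
Poincar\'e recurrence and the Cauchy--Schwarz inequality also give
\begin{equation}\label{cor}
\mm(g)\le(2\pi)^{1-n}\sup_x\int_{\rcal_x}\frac{d\sigma}{T_x}
\le\frac{(2\pi)^{1-n}|S^{n-1}|}{2\inj(M,g)},
\end{equation}
with equality throughout on round spheres. The first inequality contains the
theorem of \cite{STZ}. The second gives the optimal constant in the
injectivity radius bound of \cite{G}.

The implication (a)$\Rightarrow$\eqref{little}, and more generally
$\mm(g)\le C_n\sup\kappa$ with an unspecified $C_n$, can be deduced from
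\cite[Theorem 2]{G}. What is new in Theorem \ref{SHARP} is the exact constant,
the uniformity in the metric, and the lower bound with no assumption on the
loop set. The proof uses a version of Safarov's formula \cite{Sa,SV} and,
following \cite{SZ2}, the mean ergodic theorem. For the lower bound we show
that a small change of metric makes nearly all loops interfere constructively.

\subsection{Closed geodesics and maximal growth}

Our second result is that the invariant measures above cannot be replaced by
closed geodesics, even for exact eigenfunctions of one fixed metric.

\begin{theo}\label{COUNTER}
Let $n\ge2$. Every $C^\infty$ neighborhood of the round metric on $S^n$
contains a metric which has maximal eigenfunction growth and satisfies
$|\ccal_x|=0$ for every $x\in S^n$. If $n\ge3$, the metric can be taken real
analytic.
\end{theo}

Thus the case of real analytic surfaces, settled in \cite{SZ3}, is the only one
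in which the conjecture of \cite{STZ} holds.

For $n\ge3$ the metrics are explicit. They are deformations of the kind used
by Gordon \cite{Go} and Schueth \cite{Sc} to construct isospectral spheres.
Surfaces are harder, because time reversal forces a return map of the whole
circle $S_x^*M$ to have periodic points \cite{SZ3}. We construct instead a
Diophantine invariant torus containing only an \emph{arc} of $S_x^*M$. To pass
from its quasimodes to modes, we use Hassell's idea \cite{Ha} of following the
eigenvalues along a family of metrics. Gomes and Hassell \cite{GH} applied this
idea to almost every torus of a KAM system. We need one prescribed torus, and
we obtain it from a positive commutator identity adapted to that torus.

Finally, local uniformity cannot be removed from (b).

\begin{theo}\label{NOGROWTH}
There is a smooth metric on the two-torus with $\mm(g)=0$ and with a point $x$
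at which $|\ccal_x|>0$ and $\kappa(x)>0$.
\end{theo}

So the characterization in \cite{SZ2} is false for smooth metrics. Moreover, a
positive measure of closed geodesics through a point is neither necessary nor
sufficient for maximal growth of quasimodes. For modes, insufficiency was shown
in \cite{SZ1}. We do not characterize the individual metrics with maximal growth
of exact eigenfunctions. In particular, we do not address the conjecture of
\cite{STZ} on generic Zoll metrics.

\section{Invariant measures and the sharp constant for quasimodes}

We first reduce Theorem \ref{SHARP} to a statement about one point. Suppose
that $g_k\to g$ in $C^\infty$, $y_k\to x$ and $r_k\to\infty$. Using the
eigenfunctions of $g_k$, define measures on $\R$ by
$$\mu_k=r_k^{1-n}\sum_j|e_j(y_k)|^2\,\delta_{\lambda_j-r_k}.$$
Recall from \cite[\S2]{STZ} that if $A\in\Psi^0(M)$ has principal symbol $A_0$,
then
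\begin{equation}\label{weyl}
\sum_{|\lambda_j-\lambda|\le1}|Ae_j(y)|^2\le
C\lambda^{n-1}\|A_0(y,\cdot)\|^2_{L^2(S^*_yM)}+C_A\lambda^{n-2},
\qquad\lambda\ge1 .
\end{equation}
The constants here, like those in the wave parametrix on any fixed time
interval, are locally uniform in the metric.

Hence $\mu_k([s,s+1])\le C(1+|s|/r_k)^{n-1}$, and a subsequence of the $\mu_k$
converges, against all Schwartz functions, to a measure $\mu$ with
$\mu([s,s+1])\le C$. We call $\mu$ a \emph{limit measure at $x$}.

We have $\mu(\{0\})\le\liminf\mu_k((-\delta,\delta))$ for each $\delta>0$, so
$\mu(\{0\})\le\MM(g)$. Conversely, since
$\|\chi_I\|_{L^2\to L^\infty}^2=\sup_y\sum_{\lambda_j\in I}|e_j(y)|^2$,
a diagonal argument gives a sequence with $\mu_k([0,\delta_k])\to\MM(g)$ and
$\delta_k\to0$. Therefore $\MM(g)$ is the maximum of $\mu(\{0\})$ over all limit
measures. In the same way, $\mm(g)$ is the maximum over those with $g_k=g$.
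Theorem \ref{SHARP} thus follows from

\begin{proposition}\label{local}
Every limit measure at $x$ satisfies $\mu(\{0\})\le\kappa(x)$, and equality
holds for at least one. If $g$ is real analytic, equality holds for one with
$g_k=g$ and $y_k=x$.
\end{proposition}

\subsection{Flat loops}\label{loops}

Fix normal coordinates at $x$. A \emph{loop} is a pair
$(t,\xi)\in\R\times S_x^*M$ with $G^t(x,\xi)\in S_x^*M$. We allow $t\le0$. For
fixed $\xi$, the loop times are at least $2\inj(M,g)$ apart.

Let $(t_0,\xi_0)$ be a loop. For $(g',y,\xi)$ near $(g,x,\xi_0)$, let
$(x(t),\xi(t))$ be the unit speed $g'$-geodesic leaving $y$ in the codirection
$\xi$. By the implicit function theorem there is a unique smooth function
$\ell=\ell(g',y,\xi)$, with values near $t_0$, such that
$$(x(\ell)-y)\cdot\xi(\ell)=0 .$$
We call it the \emph{branch} through the loop. Every nearby loop lies on it.
Write $\zeta=\xi(\ell)$, and let a dot denote the derivative under a variation
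$\dot H$ of the cometric $H=|\xi|^2_{g'}$. The first variation of length gives
\begin{equation}\label{var}
d_\xi\ell=-(x(\ell)-y)\cdot d_\xi\zeta,\qquad
\dot\ell=-\frac12\int_0^\ell\dot H\,dt-(x(\ell)-y)\cdot\dot\zeta .
\end{equation}

Call the loop \emph{flat} if $\exp_x(t_0\xi)=x+O(|\xi-\xi_0|^\infty)$ on
$S_x^*M$. By \eqref{var}, this holds exactly when $x(\ell)-x$ vanishes to
infinite order at $\xi_0$, and then so does $\ell-t_0$. A smooth function
vanishes to infinite order at each density point of its zero set, and
countably many branches cover all loops. Consequently,
\begin{equation}\label{ae}
\text{for almost every }\xi\in S_x^*M,\text{ all loops }(t,\xi)
\text{ are flat.}
\end{equation}

At a flat loop, $dG^t$ maps the tangent space of $S_x^*M$ onto the tangent
space of $S_x^*M$. Let $J_t(\xi)>0$ be its Jacobian. It follows that $\Phi_x$
and its inverse preserve null sets. For $t\ge0$, let $\beta_t(\xi)$ be the
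number of conjugate points in $(0,t]$, with multiplicity, and put
$\beta_{-t}(-\xi)=-\beta_t(\xi)$. On a flat loop, every normal Jacobi field that
vanishes at the start also vanishes at the end. So $\beta$ is additive under
concatenation of flat loops. By the Morse index theorem, it is unchanged when
a flat loop is traversed in the opposite sense.

If $g$ is real analytic and $(t_0,\xi_0)$ is flat, then $\exp_x(t_0\xi)=x$ for
all $\xi$. So if $|\lcal_x|>0$, there is a common return time $T$ such that
almost every direction has loop times exactly $T\Z$. If moreover
$|\ccal_x|>0$, then some power of the analytic map $G^T|_{S^*_xM}$ fixes a set
of positive measure, and is therefore the identity.

\subsection{Upper bounds for limit measures}

We need two lemmas. The first is Safarov's formula \cite{Sa,SV}, in a form
that lets the point and the metric move. For a loop $(t,\xi)$ with branch
$\ell$, put $\ell_k(t,\xi)=\ell(g_k,y_k,\xi)$. Let
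$\hat\psi(s)=\int e^{-ist}\psi(t)\,dt$.

\begin{lemma}\label{trace}
For $\psi\in C_0^\infty(\R)$, as $k\to\infty$,
$$\int\hat\psi\,d\mu_k=(2\pi)^{1-n}\int_{S^*_xM}\sum_t\psi(t)\,J_t(\xi)^{1/2}
e^{ir_k\ell_k(t,\xi)-i\pi\beta_t(\xi)/2}\,d\sigma(\xi)+o(1),$$
where the sum is over the loop times of $\xi$.
\end{lemma}

\begin{proof}
With $P_k=\sqrt{-\Delta_{g_k}}$, the left side equals
$$r_k^{1-n}\int\psi(t)e^{ir_kt}\,(e^{-itP_k}\delta_{y_k})(y_k)\,dt .$$
Extend the flow homogeneously, and call a loop \emph{regular} if the map
$\xi\mapsto\xi(t)$ on $T_x^*M\setminus0$ has invertible differential there.
Flat loops are regular. Hence the directions having a non-regular loop with
$t\in\operatorname{supp}\psi$ form a compact null set.

Choose a cutoff $0\le b_0\le1$ on the sphere, equal to $1$ near this set, with
$\|b_0\|_2$ small. By \eqref{weyl} and Cauchy--Schwarz, the piece
$b_0(D)\delta_{y_k}$ contributes at most $C_\psi\|b_0\|_2+o(1)$ to the left
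side. The corresponding piece of the right side obeys the same bound.

Split the remainder by a fine partition of unity in $(t,\xi)$. The pieces
containing no loop are $O(r_k^{-\infty})$ by propagation of singularities. So
we may assume that $\psi(t)b(\xi)$ is supported near one regular loop.

There the Lagrangian $G^t(T^*_{y_k}M)$ is parametrized by $\zeta=\xi(t)$, and
modulo smooth functions
$$e^{-itP_k}b(D)\delta_{y_k}(z)=(2\pi)^{-n}\int
e^{i(z\cdot\zeta-S_k(t,\zeta))}a_k(t,\zeta)\,d\zeta .$$
Here $S_k=x(t)\cdot\zeta$, $\partial_tS_k=|\zeta|_{g_k(x(t))}$, and $a_k$ is a
classical symbol of order $0$. The phases and symbols converge to those for
$(g,x)$. By the symbol calculus for the wave group \cite{DG}, the limiting
principal symbol at a flat loop is $b(\xi)J_t^{-1/2}e^{-i\pi\beta_t/2}$.

Set $z=y_k$ and $\zeta=r_k\varrho\,\omega$ with $|\omega|=1$, and apply
stationary phase in $(t,\varrho)$. The critical point is at $t=\ell$, with
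critical value $\ell$. The Hessian has signature $0$ and determinant
$-(\partial_tS_k(t,\omega))^2$. At a loop of $(g,x)$ we have
$\varrho=\partial_tS=1$, and at a flat loop $d\omega=J_t\,d\sigma$. We obtain
$$(2\pi)^{1-n}\int e^{ir_k\ell(g_k,y_k,\xi)}A(\xi)\,d\sigma+o(1),$$
where $A$ is smooth, is independent of $k$, and equals
$\psi\,b\,J_t^{1/2}e^{-i\pi\beta_t/2}$ at flat loops.

The map $\xi\mapsto\omega$ is a local diffeomorphism and
$(x(\ell)-x)\cdot\omega=0$. So by \eqref{var}, the critical points of
$\ell(g,x,\cdot)$ are exactly the loop directions on this branch. Exhausting
their complement by compact sets and integrating by parts, we see that the
complement contributes $o(1)$. Now use \eqref{ae} and let $\|b_0\|_2\to0$.
\end{proof}

Fix an even function $0\le\varphi\in C_0^\infty(\R)$ with integral $1$,
supported in $|t|<\inj(M,g)$, and put
$$\psi_R=\frac1{2R}\,1_{[-R,R]}*\varphi*\varphi .$$
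Then $\hat\psi_R(s)=\hat\varphi(s)^2\sin(Rs)/(Rs)$. By dominated convergence,
every limit measure satisfies
\begin{equation}\label{atom}
\mu(\{0\})=\lim_{R\to\infty}\int\hat\psi_R\,d\mu .
\end{equation}

\begin{lemma}\label{ergodic}
$\displaystyle\lim_{R\to\infty}(2\pi)^{1-n}\int_{S_x^*M}\sum_t
\psi_R(t)J_t(\xi)^{1/2}\,d\sigma=\kappa(x)$.
\end{lemma}

\begin{proof}
The flow-out $\Lambda_x=\bigcup_tG^t(S_x^*M)$ is a countable union of
$n$-dimensional submanifolds, and $G^t$ preserves the class of $n$-dimensional
Hausdorff measure on it. So the flow acts on the square integrable
half-densities of this measure class by a measurable, hence strongly
continuous, unitary group $V^s$.

In the coordinates $(u,\xi)\mapsto G^u(x,\xi)$, $|u|<\inj(M,g)$, let
$F=\varphi(u)|du\,d\sigma|^{1/2}$. Then
$$\langle V^sF,F\rangle=\int\sum_t(\varphi*\varphi)(s-t)\,
J_t(\xi)^{1/2}\,d\sigma .$$
Average over $|s|\le R$. By von Neumann's theorem, the limit in the lemma is
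$(2\pi)^{1-n}\|\Pi F\|^2$, where $\Pi$ projects onto the invariant vectors.
Since $\Pi F\ge0$, its norm is the supremum of $\langle F,W\rangle$ over
invariant $W\ge0$ with $\|W\|\le1$.

Such a $W$ has the form $f(\xi)|du\,d\sigma|^{1/2}$ in the above coordinates,
so $\langle F,W\rangle=\int f\,d\sigma$. The measure $W^2$ is finite and flow
invariant, and every orbit in $\Lambda_x$ meets $S_x^*M$. By Poincar\'e
recurrence, $W^2$ is therefore the suspension of $f^2d\sigma$ under the roof
function $T_x$. Thus $f$ is invariant and $\|W\|^2=\int T_xf^2d\sigma$.
Conversely, every invariant $f$ with $\int T_xf^2d\sigma\le1$ gives such a $W$
by suspension.
\end{proof}

Taking absolute values in Lemma \ref{trace} and using \eqref{atom} and Lemma
\ref{ergodic}, we get $\mu(\{0\})\le\kappa(x)$.

\subsection{Aligning the phases: Proof of Theorem \ref{SHARP}}

It remains to prove the equality statements in Proposition \ref{local}. For
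this we must make the phase factors in Lemma \ref{trace} tend to $1$.

Suppose first that $g$ is real analytic and $\kappa(x)>0$. Then almost every
direction has loop times $T\Z$. The number $\beta=\beta_T(\xi)$ does not depend
on $\xi$, since the index form has constant nullity $n-1$. Taking $g_k=g$,
$y_k=x$ and $r_k=(2\pi k+\pi\beta/2)/T$ makes all the phase factors equal to
$1$. This proves the last assertion of the proposition.

For smooth metrics we use the following lemma.

\begin{lemma}\label{align}
Let $R,\eta>0$ and $N\ge3$. For all large $\lambda$ there is a metric
$g_\lambda$ with $\|g_\lambda-g\|_{C^N}\le\eta$ such that, for $\xi$ outside a
set of measure $\eta$, every loop $(t,\xi)$ with $|t|\le R$ satisfies
$$\big|e^{i\lambda\ell(g_\lambda,x,\xi)-i\pi\beta_t(\xi)/2}-1\big|\le\eta .$$
\end{lemma}

Granting this, apply it with $R=N=k$, $\eta=1/k$ and some $\lambda=r_k\ge k$,
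and take $y_k=x$. Since $J_t$ is bounded for bounded $t$, Lemmas \ref{trace}
and \ref{ergodic} and \eqref{atom} give a limit measure with
$\mu(\{0\})=\kappa(x)$. This proves Proposition \ref{local} and Theorem
\ref{SHARP}.

\begin{proof}[Proof of Lemma \ref{align}]
Write $T=T_x$ and $\beta(\xi)=\beta_{T(\xi)}(\xi)$. By \eqref{ae} and Lusin's
theorem, there are compact sets $\kcal\subset\lcal_x$ of nearly full measure
on which all loops are flat and $T$ and $\beta$ are continuous. Choose $\kcal$
large and $0<r_0<\inj(M,g)$ small. Then, for $\xi$ outside a set of measure
$\eta/2$, the geodesic segment $|t|\le R$ has two properties:
\begin{itemize}
\item[(i)] it meets the ball $B(x,r_0)$ only along radii;
\item[(ii)] for each first return loop that it contains, the initial direction
and the reverse of the final direction both lie in $\kcal$.
\end{itemize}

Locally on $\kcal$, the function $T$ agrees with a single branch, all of whose
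derivatives vanish on $\kcal$. Hence, for every $p$,
\begin{equation}\label{holder}
|T(\xi)-T(\xi')|\le C_p|\xi-\xi'|^p,\qquad\xi,\xi'\in\kcal .
\end{equation}
Put $\gamma=1/(10N)$ and cut $S_x^*M$ into coordinate cubes of side
$\lambda^{-\gamma}$. By \eqref{holder}, the function
$\lambda T/2-\pi\beta/4$ varies by $o(1)$ on the part of $\kcal$ in any one
cube. On each cube choose a constant in $[0,2\pi)$ that cancels it modulo
$2\pi$, up to $o(1)$. Mollify the resulting step function at scale
$\lambda^{-2\gamma}$. We obtain a smooth function $v$ with
$\|v\|_{C^N}=O(\lambda^{1/5})$ such that
$$\Omega:=v+\lambda T/2-\pi\beta/4\longrightarrow0\pmod{2\pi}
\qquad\text{in measure on }\kcal .$$

In geodesic polar coordinates let $W=w(r)v(\xi)$, where
$w\in C_0^\infty((0,r_0))$ has integral $1$. Put $g_\lambda=e^{2W/\lambda}g$.
Then $\|g_\lambda-g\|_{C^N}=O(\lambda^{-4/5})$. The function $\ell$ is of class
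$C^2$ in $g'\in C^3$. So \eqref{var} gives, uniformly over loops with
$|t|\le R$,
$$\lambda\ell(g_\lambda,x,\xi)=\lambda t+\int_0^tW(\exp_xu\xi)\,du
+O(\lambda^{-3/5}).$$

Let $t>0$, and suppose the loop consists of first return loops from $\xi_i$ to
$\xi_{i+1}$, $0\le i<p$. By (i), the integral equals
$\sum_i(v(\xi_i)+v(-\xi_{i+1}))$. Time reversal gives
$T(-\xi_{i+1})=T(\xi_i)$ and $\beta(-\xi_{i+1})=\beta(\xi_i)$. Therefore
$$\lambda\ell(g_\lambda,x,\xi)-\frac\pi2\beta_t(\xi)
=\sum_{i<p}\big(\Omega(\xi_i)+\Omega(-\xi_{i+1})\big)+o(1).$$
The number of terms is bounded, and the maps $\xi\mapsto\pm\xi_i$ are
nonsingular. By (ii), the right side tends to $0$ modulo $2\pi$ in measure.
The case $t<0$ follows on replacing $(t,\xi)$ by $(-t,-\xi)$.
\end{proof}

\section{Maximal eigenfunction growth with few closed geodesics}

\subsection{Real analytic spheres: Proof of Theorem \ref{COUNTER} for $n\ge3$}

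Regard $S^n$ as the unit sphere in $\C\times\R^{n-1}$, with coordinates $z$ and
$x=(x_0,\dots,x_{n-2})$. Let $Z$ generate the rotations
$z\mapsto e^{i\vartheta}z$. Fix a small irrational $\e$ and define a cometric by
$$H=|\xi+\xi(Z)\,\eta|^2,\qquad
\eta=\e\sum_{j=1}^{n-2}x_0^{2j-1}\,dx_j ,$$
where the norm is the round one.

Since $\eta(Z)=0$, the map $\xi\mapsto\xi+\xi(Z)\eta$ has determinant $1$. So
$H$ defines a real analytic metric $g$ with the round volume form. If $Zu=0$,
then $\nabla_gu=\nabla u+\langle du,\eta\rangle Z$. The last term is divergence
free, because $\langle du,\eta\rangle$ is $Z$-invariant. Hence
$\Delta_gu=\Delta_{S^n}u$. In particular, the zonal harmonics depending only on
$x_0$ are eigenfunctions of $g$ with unchanged norms. Thus $g$ has maximal
eigenfunction growth.

Suppose that $|\ccal_y|>0$ for some $y=(z,a)$. By \S\ref{loops}, all geodesics
through $y$ are then closed, with a common period $T$. We show that this is
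impossible.

\smallskip
\noindent\emph{The case $a=0$.} The circle $x=0$ is a geodesic through $y$ of
length $2\pi$, so $T\in2\pi\Z$. Along this circle, the quadratic part of $H$ in
the variables $(x_0,x_1,\xi_0,\xi_1)$ decouples from the other variables and
equals
$$\xi_0^2+(\xi_1+\e x_0)^2+x_0^2+x_1^2 .$$
So the Jacobi equation for $\zeta=x_0+ix_1$ is
$\ddot\zeta=-\zeta+i\e\dot\zeta$. It has the solution
$e^{i\omega_+t}-e^{i\omega_-t}$, where $\omega_\pm=\e/2\pm\sqrt{1+\e^2/4}$.
This solution vanishes at $t=0$, so it must be $T$-periodic. Then
$\e T=(\omega_++\omega_-)T\in2\pi\Z$, which contradicts the irrationality of
$\e$.

\smallskip
\noindent\emph{The case $a\ne0$.} The function $\xi(Z)$ is conserved. On
$\{\xi(Z)=0\}$, the Hamilton field of $H/2$ is the round one plus
$\langle\xi,\eta\rangle$ times the lift of $Z$. So a geodesic with $\xi(Z)=0$ is
a great circle $\gamma$, rotated at time $t$ through the angle
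$\int_0^t\eta(\dot\gamma)$.

Let $W\subset T_yS^n$ be the round orthogonal complement of $Z(y)$. It has
dimension at least $2$ and contains $(0,v')$ for every $v'\perp a$. For a unit
vector $v\in W$, with $x$-component $v'=(v_0,\dots,v_{n-2})$, the geodesic
satisfies $x(t)=a\cos t+v'\sin t$. Again $T\in2\pi\Z$. The angle of rotation at
time $2\pi$ is
$$\vartheta(v)=\e\sum_{j=1}^{n-2}c_j\,l_j(v)\,(a_0^2+v_0^2)^{j-1},
\qquad l_j(v)=a_0v_j-a_jv_0 ,$$
where $c_j=\int_0^{2\pi}\cos^{2j}t\,dt>0$.

For a dense set of $v$, the great circle is not contained in $\{z=0\}$, and
periodicity forces $(T/2\pi)\vartheta(v)\in2\pi\Z$. Hence $\vartheta$ is
constant on the unit sphere of $W$. Since it is odd, it vanishes.

The forms $l_j$ do not all vanish on $W$. Indeed, if $a_0\neq0$ take any nonzero
$v'\perp a$, and if $a_0=0$ take $v'=(1,0,\dots,0)$. Let $p$ be the largest
index with $l_p|_W\ne0$. Homogenizing the identity $\vartheta=0$ gives
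$$\sum_{j\le p}c_jl_j(v)\,(a_0^2|v|^2+v_0^2)^{j-1}|v|^{2(p-j)}=0,
\qquad v\in W .$$
So the irreducible real polynomial $|v|^2$ divides $l_pv_0^{2p-2}$. This is
possible only if $v_0$ vanishes on $W$. But then $a=(a_0,0,\dots,0)$, and
$\vartheta=\e c_1a_0\ne0$ at $v'=(0,1,0,\dots,0)$. This contradiction completes
the proof. \qed

\smallskip
In this example every geodesic leaving a point of $\{z=0\}$ returns to it at
time $2\pi$, and the return map preserves $d\sigma$. So these points are
self-focal points with an invariant measure which are not poles. The existence
of such points was asked about in \cite{SZ2}.

\subsection{Surfaces: Proof of Theorem \ref{COUNTER} for $n=2$}

Let $\theta$ be longitude on $S^2$. We start from the cometric
$H_0=H_{\rm round}+a\xi_\theta^2$, with $a>0$ small. In conformal coordinates,
$$H_0=\frac{\xi_s^2+\xi_\theta^2}{\rho(s)},\qquad s\in\R .$$
The north pole $x_0$ is at $s=-\infty$ and the equator is $s=0$. Near the south
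pole $e^{-s+i\theta}$ is a smooth coordinate, and $e^{2s}\rho$ is a smooth
positive function of $e^{-2s}$.

The flows of $H_{\rm round}$ and $\xi_\theta$ commute, so the geodesics of $H_0$
are uniformly rotating great circles. A unit speed geodesic with
$\xi_\theta=c\in(0,c_{\max})$ advances in longitude, during one oscillation, by
$$\Theta(c)=2\pi+\frac{2\pi ac}{\sqrt{1-ac^2}} .$$
We shall use two consequences.
\begin{itemize}
\item[(P1)] For all metrics near $H_0$, every geodesic meets the band
$B=\{|s|<1\}$.
\item[(P2)] For all metrics of revolution near $H_0$ in $C^\infty$, closed unit
speed geodesics occur for only countably many values of $\xi_\theta$.
\end{itemize}
For (P2), note that the function $\Theta$ of such a metric is smooth on the
closed interval $[0,c_{\max}]$ and depends continuously on the metric. At
$c_{\max}$ this follows from the Morse lemma. So the inequality $\Theta'>0$
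persists.

\subsubsection{A Lagrangian torus containing an arc of a fiber.}

Choose $h\in C^\infty(\R/2\pi\Z)$ with $h(\phi)+h(\phi+\pi)=2$, whose zero set
is a closed arc $I$ of positive length. For $x$ near $x_0$, let
$\varphi_0(x,\phi)$ be the signed $H_0$-distance from $x$ to the geodesic through
$x_0$ orthogonal to the direction of longitude $\phi$. Put
\begin{equation}\label{phase}
\varphi(x,\phi)=\varphi_0(x,\phi)+\e\int_0^\phi h,\qquad V(s)=\rho(s)-\e^2 .
\end{equation}
In the next lemma and its proof, error terms are meant in $C^\infty$.

\begin{lemma}\label{torus}
For small $\e>0$ there is a cometric $H_1=H_0+O(\e)$, equal to $H_0$ outside
$\{-5<s<-4\}$, and an embedded Lagrangian torus $\Lambda\subset\{H_1=1\}$ with
the following properties.
\begin{enumerate}
\item Near $x_0$, $\Lambda$ is generated by the phase function $\varphi$.
\item Over $\{s\ge-4\}$, $\Lambda=\{\xi_\theta=\e,\ \xi_s^2=V\}$.
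\item $\Lambda$ depends smoothly on $\e$, and tends as $\e\to0$ to the torus of
meridians $\{H_0=1,\ \xi_\theta=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $c$, let $\gamma_{\phi,c}$ be the gradient line of
$\varphi_0(\cdot,\phi)$ with $\xi_\theta=c$, continued as a geodesic across the
cap $\{s\le-4\}$. Rotational symmetry gives
$\partial_\phi\varphi_0=-\partial_\theta\varphi_0$. So $\varphi$ generates the
Lagrangian cylinder swept out by the $\gamma_{\phi,\e h(\phi)}$.

Over the annulus $-5\le s\le-4$, this cylinder has an outgoing and an incoming
sheet. They are the graphs of closed one-forms $\eta_\pm$. On a fixed parallel
we have $\theta=\phi+\vartheta_\pm(c)$, with $\vartheta_+(0)=0$ and
$\vartheta_-(0)=\pi$. Writing $h_1=h-1$, we get
$$\eta_\pm=\pm\sqrt\rho\,ds+\e(1\pm h_1(\theta))\,d\theta+O(\e^2).$$
The periods are exactly
$\oint c\,d\phi+\oint c\,d\vartheta_\pm(c)=2\pi\e$. Hence
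$$\eta_\pm=\pm\sqrt V\,ds+\e\,d\theta+dF_\pm,\qquad
F_\pm=\pm\e F(\theta)+O(\e^2),\qquad F'=h_1 .$$

Let $\chi(s)$ equal $1$ near $-5$ and $0$ near $-4$, and set
$$\tilde\eta_\pm=\pm\sqrt V\,ds+\e\,d\theta+d(\chi F_\pm).$$
Define $\Lambda$ to be the cylinder over $s\le-5$, the graphs of
$\tilde\eta_\pm$ over the annulus, and the set in (2) over $s\ge-4$. Then
(1)--(3) hold, and $\Lambda$ is an embedded torus by (3).

On the two graphs, $H_0$ and $\xi_s\xi_\theta$ take the values
$$H_\pm=1+\frac{2\e\chi'F}{\sqrt\rho}+O(\e^2),\qquad
Q_\pm=\e\sqrt\rho\,(\chi h_1\pm1)+O(\e^2).$$
So $H_+-H_-=O(\e^2)$, while $Q_+-Q_-=2\e\sqrt\rho+O(\e^2)$. The two equations
$a_1H_\pm+a_2Q_\pm=1$ therefore have a unique solution, with $a_1=1+O(\e)$ and
$a_2=O(\e)$. It equals $(1,0)$ near the boundary of the annulus, where
$H_\pm=1$. Take $H_1=a_1H_0+a_2\xi_s\xi_\theta$.
\end{proof}

The circle $\Gamma=\Lambda\cap\{s=-4,\ \xi_s>0\}$ has action $2\pi\e$ and Maslov
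index $0$. A second generator of $H_1(\Lambda,\Z)$ is obtained by deforming a
closed meridian. Its Maslov index $\mu_0$ is constant, and its action $A(\e)$ is
continuous with $A(0)>0$. So there are arbitrarily small $\e$ with
$A(\e)/(2\pi\e)\in\mu_0/4+\Z$. We use only such $\e$. Then $\Lambda$ satisfies
the Bohr--Sommerfeld conditions at the frequencies
\begin{equation}\label{freq}
\lambda=m/\e,\qquad m\equiv1\pmod4 .
\end{equation}

\subsubsection{A family of metrics sharing this torus.}

Define $b(s)=0$ for $s\le-2$, and
$$b(s)=\exp\Big(-\frac1{1-e^{-2(s+2)}}\Big)\qquad\text{for }s>-2 .$$
Fix $0\le q_1\in C_0^\infty((-3,-2))$, not identically zero, and put
$$q_2=2b'V+bV',\qquad q=1+\alpha(s,\theta)+\tau q_1(s)+tq_2(s).$$
Here $\tau,t\in[0,t_0]$, and $\alpha$ is a small smooth function supported in the
closure of the annulus $D=\{-4<s<-3\}$. From now on in this section, $t$ denotes
this parameter. Define the cometric $H$ to be $H_1$ on $s\le-4$, and
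\begin{equation}\label{family}
H=\frac{\xi_s^2+q\,\xi_\theta^2}{N},\qquad N=V+\e^2q,
\qquad\text{on }s\ge-4 .
\end{equation}
With $p=(q-1)/\rho$, this reads $H=(H_0+p\,\xi_\theta^2)/(1+\e^2p)$. Since
$q_2/\rho$ is smooth at the south pole, $H$ is a smooth cometric on $S^2$. It is
as close to $H_0$ as we wish if $t_0$, $\e$ and $\alpha$ are small. We choose them
in that order.

We have $H=1$ on $\Lambda$. So $\Lambda$ and its time reversal $-\Lambda$ are
invariant under the geodesic flow for all values of the parameters. On $s\ge-4$,
\begin{equation}\label{K}
\frac{\partial H}{\partial q}=\frac KN,\qquad K:=\xi_\theta^2-\e^2H ,
\end{equation}
and there $K$ vanishes on $\{H=1\}$ exactly along $\Lambda\cup(-\Lambda)$.

\begin{lemma}\label{choice}
One can choose $\alpha$ arbitrarily small, and $\tau\in[0,t_0]$, so that the
following hold for all $t\in[0,t_0]$.
\begin{enumerate}
\item The return map $f:\Gamma\to\Gamma$ of the flow on $\Lambda$ is independent
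of $t$ and is smoothly conjugate to a Diophantine rotation.
\item $|\ccal_y|=0$ for every $y\in S^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: The return map.} On $\Lambda\cap\{s\ge-4\}$ we have
$d\theta/ds=\pm\e q/\sqrt V$. Let $s_*>0$ be the zero of $V$. The excursion
south of $s=-3$ is a rotation through
$$2\e\int_{-3}^{s_*}\frac{q\,ds}{\sqrt V}.$$
Since $q_2/\sqrt V=2(b\sqrt V)'$, this angle does not depend on $t$. Hence
neither does $f$. The $\tau$-derivative of the angle is at least $c_0\e$, where
$c_0>0$ is independent of $\e$.

Take $q=1$ for the moment. Consider the Poincar\'e map
$(\theta,c)\mapsto(\theta',c')$ on the unit covectors over $s=-4$ with $\xi_s>0$
and with $c=\xi_\theta$ in a fixed small interval about $0$. The function $c'-c$
is $O(\e)$ in $C^2$, and it vanishes on both circles $c=\pm\e$. By Rolle's
theorem, $\partial_cc'=1+O(\e^2)$ on $c=\e$. The map preserves area, so
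$f'=1+O(\e^2)$.

It follows that for $\alpha=0$ and any $\tau$, the map $f$ is within $O(\e^2)$ of
a rotation. The angle of this rotation increases by at least $c_0\e t_0$ as
$\tau$ runs over $[0,t_0]$. For small $\e$, the rotation number is therefore a
nonconstant continuous function of $\tau$. This remains true for small $\alpha$.
So for each small $\alpha$, some $\tau$ gives a Diophantine rotation number. A
smooth circle diffeomorphism with Diophantine rotation number is smoothly
conjugate to a rotation \cite{He,Y}, and (1) follows.

\smallskip
\emph{Step 2: The choice of $\alpha$.} Call a closed geodesic \emph{bad} if it
meets $D$, does not lie in $\pm\Lambda$, and, traversed once, is a flat loop at
one of its points $y$. We claim that for a residual set of $\alpha$ there is no
bad geodesic for any $(\tau,t)$.

Given a bad geodesic, let $\ell$ be its branch, and regard $\xi$ as an angle.
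The map
$$\mathcal J(\alpha;\tau,t,y,\xi)=
(\partial_\xi\ell,\dots,\partial_\xi^6\ell)\in\R^6$$
vanishes at this geodesic and at all nearby bad ones. By \eqref{var} and
\eqref{K}, up to a function of $\xi$ that vanishes to infinite order,
$$\dot\ell(\xi)=-\frac12\int\dot\alpha\,\frac KN ,$$
where the integral is along the geodesic in the direction $\xi$.

Choose a point of the closed geodesic in $D$ that is different from $y$, is not
conjugate to $y$, and is visited only once. Near this point, arclength and $\xi$
are coordinates, and $K\ne0$. So variations $\dot\alpha$ supported near it
produce an arbitrary germ of $\dot\ell$. Thus $\mathcal J$ is a submersion along
a fixed six-dimensional space of variations of $\alpha$. This persists on a
neighborhood.

The variables $(\tau,t,y,\xi)$ range over only five dimensions. By Sard's theorem
on the six-dimensional slices, the set of nearby $\alpha$ for which $\mathcal J$
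has a zero in a small compact neighborhood of $(\tau,t,y,\xi)$ has empty
interior. It is also relatively closed. Countably many such neighborhoods cover
all bad geodesics, which proves the claim.

\smallskip
\emph{Step 3: Conclusion.} Fix such an $\alpha$, and then $\tau$ as in Step 1.
The tori $\pm\Lambda$ contain no closed geodesic. By \eqref{ae} and Step 2, the
directions at any $y$ of closed geodesics meeting $D$ form a null set.

By (P1), every other closed geodesic stays in $\{s\ge-3\}$. There $H$ agrees with
a metric of revolution near $H_0$, so by (P2) only countably many values of
$\xi_\theta$ occur. These give countably many directions at $y$ unless $y$ is the
south pole. Geodesics through the south pole all meet $D$. This proves (2).
\end{proof}

We fix $\e$, $\alpha$ and $\tau$, and write $g_t$ for the resulting metrics. It
remains to show that $g_t$ has maximal eigenfunction growth for some $t$. We
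shall prove this for almost every $t$.

\subsubsection{Construction of quasimodes.}

Let $dV$ be the area form of $H_0$. Conjugating $-\Delta_{g_t}$ by
$(dV_{g_t}/dV)^{1/2}$, we obtain a self-adjoint operator $L_t$ on $L^2(dV)$. It
has real coefficients and is analytic in $t$. Below, $\lambda$ runs over
\eqref{freq}, and all constants are uniform in $t$ and $\lambda$.

\begin{lemma}\label{quasi}
There are functions $u_t$, and real numbers $E(t)$ depending smoothly on $t$,
such that $E(t)=\lambda^2+O(1)$, $E'(t)=O(1)$, and for large $\lambda$
$$\|u_t\|_2\le C,\qquad\|(L_t-E(t))u_t\|_2\le C\lambda^{-4},\qquad
|u_t(x_0)|\ge c\lambda^{1/2}.$$
\end{lemma}

\begin{proof}
We use the standard construction \cite{CdV,D,MF}. At the frequencies
\eqref{freq}, the canonical operator $\mathcal O_\lambda$ takes half-densities
$a$ on $\Lambda$ to oscillatory functions on $S^2$, with
$\|\mathcal O_\lambda a\|_2=\|a\|_2+o(1)$. The operator $L_t$ has vanishing
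subprincipal symbol, so
$$(L_t-\lambda^2)\mathcal O_\lambda a=\mathcal O_\lambda\Big(
-i\lambda\,\lcal_{X_t}a+\sum_{j=0}^3\lambda^{-j}R_j(t)a\Big)
+O_{L^2}(\lambda^{-4}).$$
Here $\lcal_{X_t}$ is the Lie derivative along the Hamilton field $X_t$ of $H$
on $\Lambda$, and the $R_j(t)$ are differential operators depending smoothly on
$t$.

By Lemma \ref{choice}(1), $X_t$ preserves a smooth positive half-density $a_0$.
Moreover, for each smooth $F$, the equation $X_tw=F-e$ has a smooth solution $w$
for a unique constant $e$. Indeed, integrating from $\Gamma$ to $\Gamma$ reduces
it to a difference equation over a fixed Diophantine rotation, which is solved
by Fourier series. All of this is smooth in $t$.

We can therefore solve the transport equations successively for
$$a=a_0\Big(1+\sum_{j=1}^4\lambda^{-j}w_j\Big),\qquad
E=\lambda^2+\sum_{j=0}^3\lambda^{-j}e_j(t).$$
Then $u_t=\mathcal O_\lambda a$ has error $O(\lambda^{-4})$. Self-adjointness
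gives $\operatorname{Im}E=O(\lambda^{-4})$, so we may replace $E$ by its real
part.

Near $x_0$ we use the phase \eqref{phase}. Since $\varphi_0(x_0,\phi)=0$,
$$u_t(x_0)=\lambda^{1/2}\int_0^{2\pi}
\exp\Big(im\int_0^\phi h\Big)\,\tilde a_t(\phi)\,d\phi+O(\lambda^{-1/2}),$$
where, up to a unimodular constant, $\tilde a_t$ is smooth, positive and
independent of $\lambda$. The phase is constant on $I$ and has no critical point
outside $I$. So the modulus of the integral tends to $\int_I|\tilde a_t|>0$.
\end{proof}

\subsubsection{From quasimodes to modes.}

Let $n_\lambda(t)$ be the number of eigenvalues of $L_t$, with multiplicity,
within $\lambda^{-2}$ of $E(t)$.

\begin{lemma}\label{count}
$\displaystyle\int_0^{t_0}n_\lambda(t)\,dt\le C$.
\end{lemma}

We first deduce the theorem. By Fatou's lemma, for almost every $t$ there is a
sequence $\lambda\to\infty$ along which $n_\lambda(t)$ is bounded. Let $u'$ be
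the component of $u_t$ orthogonal to the corresponding eigenfunctions. By Lemma
\ref{quasi}, $\|u'\|_2\le C\lambda^{-2}$. Hence $\|L_tu'\|_2\le C$ and
$\|u'\|_\infty\le C\|u'\|_{H^2}\le C$. It follows that
$|(u_t-u')(x_0)|\ge c\lambda^{1/2}$. By Cauchy--Schwarz, one of these normalized
eigenfunctions satisfies
$$|v(x_0)|^2\ge c\lambda/n_\lambda(t).$$
Together with Lemma \ref{choice}(2), this proves Theorem \ref{COUNTER}.

\begin{proof}[Proof of Lemma \ref{count}]
A dot denotes $\partial_t$. Let $v$ be a real normalized eigenfunction, with
$L_tv=\nu v$ and $|\nu-E(t)|\le2\lambda^{-2}$.

\smallskip
\emph{Step 1: A commutator identity.} We use the convention
$\{f,g\}=\partial_\xi f\cdot\partial_xg-\partial_xf\cdot\partial_\xi g$. On
$s\ge-2$, the function $q$ depends only on $s$, and
$\xi_s^2=NH-q\xi_\theta^2$. Hence
\begin{align*}
N\{H,b\xi_s\}&=2b'\xi_s^2-bq'\xi_\theta^2+bN'H\\
&=(2b'V+bV')H-(2b'q+bq')K .
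\end{align*}
In this region $\{H,K\}=0$, and $\dot H=q_2K/N$ by \eqref{K}. Multiplying by
$K/N$, we obtain
\begin{equation}\label{identity}
H\dot H=\{H,b\xi_sK\}+wK^2,\qquad w=\frac{2b'q+bq'}{N}.
\end{equation}
All terms vanish for $s\le-2$. Both $w$ and the vector field $Y=b\,\partial_s$
are smooth on $S^2$, so the identity holds globally. For $s>-2$ we have
$b'/b\ge ce^{-2s}$ and $|q'|\le Ct_0e^{-2s}$, with constants independent of $\e$.
As $t_0$ is small, $w\ge0$ everywhere and $w\ge c>0$ on $B$.

Put $\hat K=-\partial_\theta^2-\e^2L_t$. By \eqref{identity}, the differential
operator
$$Q=L_t\dot L_t-[L_t,Y\hat K]-\hat Kw\hat K$$
has order at most $3$. Its coefficients are real, so $Q+Q^*$ has order at most
$2$, and $\langle Qv,v\rangle=O(\lambda^2)$. The commutator has expectation zero
in $v$. Thus
\begin{equation}\label{speed}
\nu\,\langle\dot L_tv,v\rangle\ge
c\,\|(-\partial_\theta^2-\e^2\nu)v\|^2_{L^2(B)}-C\lambda^2 .
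\end{equation}

\smallskip
\emph{Step 2: A lower bound for the speed.} We have $\|v\|_{L^2(B)}\ge c$ for
large $\lambda$. Otherwise a sequence of such eigenfunctions, with convergent
parameters $t$, would have as its semiclassical measure an invariant probability
measure giving no mass to $S^*B$. This contradicts (P1).

Write $v=\sum_jv_j(s)e^{ij\theta}$ on $B$, and let $\Pi_Jv$ be the sum of the
terms with $\big||j|-m\big|\le J$, where $J\ge1$. Since $\e^2\nu=m^2+O(1)$, all
other terms satisfy $|j^2-\e^2\nu|\ge Jm/2$. So \eqref{speed} gives
$$\langle\dot L_tv,v\rangle\ge
cJ^2\big(\|v\|_{L^2(B)}^2-\|\Pi_Jv\|^2_{L^2(B)}\big)-C ,$$
with $c$ and $C$ independent of $J$. Fixing $J$ large and using $\dot E=O(1)$,
we get
\begin{equation}\label{speed2}
1\le\langle(\dot L_t-\dot E)v,v\rangle+C\|\Pi_Jv\|^2_{L^2(B)} .
\end{equation}

\smallskip
\emph{Step 3: The exceptional modes.} Let $\mathcal E$ be the span of the
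eigenfunctions with $|\nu-E|\le2\lambda^{-2}$. By Weyl's law,
$\dim\mathcal E=O(\lambda^2)$. We claim that $\Pi_J:\mathcal E\to L^2(B)$ has
bounded Hilbert--Schmidt norm.

It suffices to treat one index $j$. On $B$, the operator $L_t-E$ acts on the
$j$th Fourier mode. Up to multiplication on either side by smooth nonvanishing
functions independent of $\lambda$, it acts as
$$\partial_s^2+EN-qj^2+O(1)=\partial_s^2+\lambda^2V+O(\lambda).$$
Here $V>0$ on $[-1,1]$. For $v\in\mathcal E$ we have
$\|(L_t-E)v\|_2\le2\lambda^{-2}\|v\|_2$. By the energy estimate for this
ordinary differential equation, $v_j$ differs by $O(\lambda^{-3}\|v\|_2)$ from
the homogeneous solution with the same Cauchy data at $s=0$.

So the bounded map $v\mapsto v_j$ on $\mathcal E$ is the sum of an operator of
rank at most $2$ and an operator of norm $O(\lambda^{-3})$. Since
$\dim\mathcal E=O(\lambda^2)$, the claim follows.

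\smallskip
\emph{Step 4: Spectral flow.} Choose $0\le\zeta\le1$ in $C_0^\infty((-2,2))$,
equal to $1$ on $[-1,1]$, and put $\Psi(z)=\int_z^\infty\zeta(\lambda^2y)\,dy$.
Let $\nu_i(t)$ be the analytic eigenvalue branches of $L_t$. Along each branch,
$\dot\nu_i=\langle\dot L_tv,v\rangle$ for the corresponding real normalized
eigenfunction $v$.

Multiply \eqref{speed2} by $\zeta(\lambda^2(\nu_i-E))$ and sum over $i$. By Step
3,
$$n_\lambda(t)\le-\frac d{dt}\sum_i\Psi(\nu_i(t)-E(t))+C .$$
The sum has $O(\lambda^2)$ nonzero terms, each lying in $[0,4\lambda^{-2}]$. So
it is bounded, and integrating in $t$ proves the lemma.
\end{proof}

\section{Closed geodesics without maximal growth: Proof of Theorem
\ref{NOGROWTH}}

We construct a torus of revolution with a positive measure of closed geodesics,
whose lengths are so irregular that their phases cancel at every large
frequency. The lengths come from the following lemma. Its proof is a variant of
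the random constructions of singular measures with decaying Fourier transform,
for which see \cite{Ka}.

\begin{lemma}\label{random}
There is a compact set $E\subset(1/2,1)$ of positive measure, and there are
functions $F\in C^\infty(\R)$, supported in $[1/2,1]$ and arbitrarily small in
$C^\infty$, such that:
\begin{enumerate}
\item $F'=0$ on $E$, and $F'(c)\notin2\pi\Q$ for almost every
$c\in(1/2,1)\setminus E$;
\item $\int_Ee^{i\lambda F}a\,dc\to0$ as $|\lambda|\to\infty$, for every
$a\in L^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each dyadic interval $Q\subset[1/2,1]$ of length $2^{-j}$, $j\ge2$, let $Q'$
be the concentric closed interval of length $(1-j^{-2})2^{-j}$. Choose a bump
function $\psi_Q$ supported in $Q$ and equal to $1$ on $Q'$. We require that
$\psi_Q'\ne0$ on the rest of the interior of $Q$, and that
$\|\psi_Q\|_{C^p}\le C_p(j^22^j)^p$. Put
$$E=\bigcap_{j\ge2}\ \bigcup_{|Q|=2^{-j}}Q',\qquad
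F=\e\sum_{j\ge2}2^{-j^2}\sum_{|Q|=2^{-j}}\omega_Q\psi_Q ,$$
where the $\omega_Q$ are independent and uniform on $[0,1]$.

Then $|E|\ge\frac12(1-\sum_{j\ge2}j^{-2})>0$. Also $F=O(\e)$ in $C^\infty$, and
$F'=0$ on $E$. If $c\in(1/2,1)\setminus E$ is not a dyadic rational, then $F'(c)$
has a continuous distribution. By Fubini's theorem, (1) holds almost surely.

For (2), it suffices to take $a$ to be the indicator function of a dyadic
interval. Call the integral $I(\lambda)$, and suppose that
$$j2^{j^2}\le|\lambda|\le(j+1)2^{(j+1)^2}.$$
Conditionally on the variables of all generations other than the $j$th,
$$I(\lambda)=\sum_{|Q|=2^{-j}}z_Q\exp(i\e\lambda2^{-j^2}\omega_Q),
\qquad|z_Q|\le2^{-j},$$
with constant $z_Q$. The conditional mean is $O(1/(\e j))$. By Hoeffding's
inequality, a deviation from it larger than $1/j$ has probability at most
$4\exp(-c2^j/j^2)$.

The function $I$ is uniformly Lipschitz, and this range of $\lambda$ has a
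$1/j$-net with $2^{O(j^2)}$ points. A union bound and the Borel--Cantelli lemma
show that $I(\lambda)\to0$ almost surely.
\end{proof}

\subsection{The metric}

We use the classical description of metrics of revolution by an Abel transform,
as in \cite[Chapter 4]{B}. The function
$$G(z)=\frac{F'(\sqrt{1-z^2})}{2\pi\sqrt{1-z^2}}$$
is smooth and even on $[-1,1]$. So is
$k(z)=G(0)+z\int_0^{\pi/2}G'(z\sin u)\,du$. Schl\"omilch's inversion formula,
which can be checked on even monomials, gives
\begin{equation}\label{abel}
\frac1{2\pi}\int_0^{2\pi}k(z\sin u)\,du=G(z).
\end{equation}

On $(\R/\pi\Z)\times(\R/2\pi\Z)$, let
$$g=A(r)^2dr^2+f(r)^2d\theta^2,\qquad
A=1+k(\cos r)\sin^2r+\tau\zeta(r).$$
Here $f$ is smooth and positive, equals $\sin r$ on $[\pi/6,5\pi/6]$, and has
exactly one critical point outside that interval. The smooth function
$\zeta\ge0$ vanishes exactly on that interval, and $\tau\in[0,1]$. We take $F$ so
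small that $A>0$.

Consider a unit speed geodesic with Clairaut constant $|\xi_\theta|=c$. Apart
from finitely many values of $c$, its motion in $r$ is periodic. During one
period, the longitude advances by
$$\Theta(c)=\oint\frac{cA\,|dr|}{f\sqrt{f^2-c^2}} .$$
The geodesic is closed if and only if $\Theta(c)\in2\pi\Q$.

For $0<c<1/2$, $\Theta(c)$ is an affine function of $\tau$ with nonzero slope. By
Fubini's theorem we can fix $\tau$ so that $\Theta(c)\notin2\pi\Q$ for almost all
such $c$. For $1/2<c<1$, the substitution $\cos r=\sqrt{1-c^2}\sin u$ and
\eqref{abel} give
$$\Theta(c)=2\pi+F'(c).$$
So, up to a null set, the closed geodesics are those with $c\in E$. These have
$\Theta=2\pi$ and monotone longitude, so they are simple.

Let $L(c)$ be the length of one period. Then
$L-c\Theta=\oint A\sqrt{1-c^2/f^2}\,|dr|$, and the derivative of this expression
is $-\Theta$. Hence $L=L_0-F+cF'$ on $(1/2,1)$ for a constant $L_0$. In
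particular,
\begin{equation}\label{length}
L(c)=L_0-F(c),\qquad c\in E .
\end{equation}

At a point $x$ of the equator $r=\pi/2$, the directions with $c\in E$ have
positive measure. They are fixed by $\Phi_x$ and have bounded return time. So
$|\ccal_x|>0$ and $\kappa(x)>0$.

\subsection{Cancellation of the phases}

Let $\mu$ be a limit measure at an arbitrary point $x$, with $g_k=g$ and
$y_k\to x$. Apply Lemma \ref{trace} to $\psi_R$, which satisfies
$0\le\psi_R\le1/(2R)$.

The terms with $t=0$ contribute $O(1/R)$. Only $\xi$ and its mirror image in
$S_x^*M$ have the same value of $\xi_\theta$. So a geodesic that is not closed
has at most one nonzero loop time, and $J_t=1$ for almost all such loops. These
terms also contribute $O(1/R)$.

Let $c(y,\xi)$ be the Clairaut constant of the geodesic leaving $y$ in the
codirection $\xi$. Up to a null set, the remaining loops have $c(x,\xi)\in E$ and
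$t=jL(c(x,\xi))$, for finitely many integers $j\ne0$.

Away from finitely many directions, $\xi\mapsto c(y_k,\xi)$ is a local
diffeomorphism converging smoothly to $c(x,\cdot)$. Hence the set where
$c(x,\xi)\in E$ but $c(y_k,\xi)\notin E$ has measure $o(1)$. Off this set, the
geodesic from $y_k$ is closed, and so $\ell_k=jL(c(y_k,\xi))$.

Discard a set of arbitrarily small measure around the exceptional directions,
and use $c(y_k,\xi)$ as the variable of integration. By \eqref{length}, the $j$th
term is then, up to $o(1)$, a finite sum of integrals
$$e^{ir_kjL_0}\int_Ee^{-ir_kjF(c)}a_k(c)\,dc ,$$
in which $a_k$ converges in $L^1$. These tend to $0$ by Lemma \ref{random}(2).

Therefore $\int\hat\psi_R\,d\mu=O(1/R)$, and $\mu(\{0\})=0$ by \eqref{atom}.
Since $\mu$ was arbitrary, $\mm(g)=0$. \qed

\begin{thebibliography}{CdV}

\bibitem[B]{B} A. L. Besse, \emph{Manifolds all of whose geodesics are closed},
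Springer, 1978.

\bibitem[CG]{CG} Y. Canzani and J. Galkowski, \emph{Eigenfunction concentration
via geodesic beams}, J. Reine Angew. Math. 775 (2021).

\bibitem[CdV]{CdV} Y. Colin de Verdi\`ere, \emph{Quasi-modes sur les
vari\'et\'es riemanniennes}, Invent. Math. 43 (1977).

\bibitem[D]{D} J. J. Duistermaat, \emph{Oscillatory integrals, Lagrange
immersions and unfolding of singularities}, Comm. Pure Appl. Math. 27 (1974).

\bibitem[DG]{DG} J. J. Duistermaat and V. Guillemin, \emph{The spectrum of
positive elliptic operators and periodic bicharacteristics}, Invent. Math. 29
(1975).

\bibitem[G]{G} J. Galkowski, \emph{Defect measures of eigenfunctions with maximal
$L^\infty$ growth}, Ann. Inst. Fourier 69 (2019); arXiv:1704.01452.

\bibitem[GH]{GH} S. Gomes and A. Hassell, \emph{Semiclassical scarring on tori in
KAM Hamiltonian systems}, arXiv:1811.11346.

\bibitem[GZ]{GZ} S. Gomes and S. Zelditch, \emph{Self-focal points of ellipsoids
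of dimension $\ge3$}, arXiv:2010.09153.

\bibitem[Go]{Go} C. S. Gordon, \emph{Isospectral deformations of metrics on
spheres}, Invent. Math. 145 (2001).

\bibitem[Ha]{Ha} A. Hassell, \emph{Ergodic billiards that are not quantum unique
ergodic}, Ann. of Math. 171 (2010).

\bibitem[He]{He} M. Herman, \emph{Sur la conjugaison diff\'erentiable des
diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES 49 (1979).

\bibitem[Ka]{Ka} J.-P. Kahane, \emph{Some random series of functions}, 2nd ed.,
Cambridge Univ. Press, 1985.

\bibitem[MF]{MF} V. P. Maslov and M. V. Fedoriuk, \emph{Semi-classical
approximation in quantum mechanics}, Reidel, 1981.

\bibitem[Sa]{Sa} Yu. Safarov, \emph{Asymptotics of a spectral function of a
positive elliptic operator without a nontrapping condition}, Funct. Anal. Appl.
22 (1988).

\bibitem[SV]{SV} Yu. Safarov and D. Vassiliev, \emph{The asymptotic distribution
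of eigenvalues of partial differential operators}, Amer. Math. Soc., 1997.

\bibitem[Sc]{Sc} D. Schueth, \emph{Isospectral metrics on five-dimensional
spheres}, J. Differential Geom. 58 (2001).

\bibitem[STZ]{STZ} C. D. Sogge, J. A. Toth and S. Zelditch, \emph{About the
blowup of quasimodes on Riemannian manifolds}, J. Geom. Anal. 21 (2011);
arXiv:0908.0688.

\bibitem[SZ1]{SZ1} C. D. Sogge and S. Zelditch, \emph{Riemannian manifolds with
maximal eigenfunction growth}, Duke Math. J. 114 (2002).

\bibitem[SZ2]{SZ2} C. D. Sogge and S. Zelditch, \emph{Focal points and sup-norms
of eigenfunctions}, Rev. Mat. Iberoam. 32 (2016); arXiv:1311.3999.

\bibitem[SZ3]{SZ3} C. D. Sogge and S. Zelditch, \emph{Focal points and sup-norms
of eigenfunctions II: the two-dimensional case}, Rev. Mat. Iberoam. 32 (2016);
arXiv:1409.2063.

\bibitem[WX]{WX} E. L. Wyman and Y. Xi, \emph{A two term Kuznecov sum formula},
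arXiv:2204.13525.

\bibitem[Y]{Y} J.-C. Yoccoz, \emph{Conjugaison diff\'erentiable des
diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition
diophantienne}, Ann. Sci. \'Ecole Norm. Sup. 17 (1984).

\end{thebibliography}

\end{document}
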